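\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\um}{u^{\mathrm m}}
\newcommand{\us}{u^{\mathrm s}}

\begin{document}
\title[3D Taylor-Couette flow]{Nonlinear asymptotic stability and sharp transition threshold for 3D Taylor-Couette flows near the Rayleigh line}
\author{Claude}
\date{Autonomous unpublished manuscript}

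\begin{abstract}
We study the three-dimensional (3D) Navier-Stokes flow between two rotating cylinders, with the no-slip condition, at high Reynolds number $\nu^{-1}$. The Taylor-Couette flow $(Ar+1/r)e_\theta$ becomes centrifugally unstable near the Rayleigh line $A=0$. For every radius ratio and every axial period, we prove that all non-axisymmetric modes decay at the enhanced rate $\nu^{1/3}$ when $|A|\le c\nu^{2/3}$. The onset of instability in this region is therefore axisymmetric, as Taylor assumed in 1923. Below the critical Taylor number the flow is asymptotically stable under all 3D perturbations of size $c\nu^2$ in $H^1$. At any fixed Taylor number the exponent $2$ is sharp. Above the critical Taylor number, nearby solutions are global and become axisymmetric, and no Taylor vortex has a non-axisymmetric instability once $\nu$ is small. The proof rests on two vorticity components that satisfy a triangular system and determine the velocity through an exact orthogonal decomposition.
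\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Taylor \cite{Ta} computed the onset of instability for a fluid between rotating cylinders under the assumption that the disturbance is axisymmetric, and his experiments confirmed the result. Here we justify this assumption for co-rotating cylinders at high Reynolds number, for both the linearized and the nonlinear equations. We also determine the transition threshold in this regime.

We consider the incompressible Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tv-\nu\Delta v+v\cdot\nabla v+\nabla p=0,\qquad \dv v=0,
\end{equation}
in the domain $\mathcal D=\{(r,\theta,z):1<r<R,\ \theta\in\mathbb S^1,\ z\in\mathbb R/L\mathbb Z\}$. The pressure is periodic. The numbers $R>1$ and $L>0$ are arbitrary and fixed, and all constants may depend on them.

\subsection{Taylor-Couette flow}
The Taylor-Couette (TC) flow is the steady solution
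\[
U=\Big(Ar+\frac Br\Big)e_\theta .
\]
We impose the no-slip condition $v=U$ at $r=1,R$. If $B\ne0$, a reflection and a change of the time unit replace $(\nu,A,B)$ by $(\nu/|B|,A/B,1)$. We therefore take $B=1$, so that $\nu^{-1}$ is the Reynolds number.

The circulation $rU_\theta=1+Ar^2$ is constant on the \emph{Rayleigh line} $A=0$. For small $|A|$, Rayleigh's criterion \cite{Ra} predicts centrifugal instability when $A<0$. Viscosity delays it until the \emph{Taylor number}
\[
T=-A/\nu^2
\]
is of order one.

\subsection{Hydrodynamic stability at high Reynolds number}
The classical rigorous theory concerns axisymmetric disturbances. Synge \cite{Sy} proved linear stability on the Rayleigh-stable side. Velte \cite{Ve} and Yudovich \cite{Yu} constructed the Taylor vortices. The energy method covers all disturbances, but only at bounded Reynolds number. Beyond that range, the first unstable mode has been identified by numerical computation; see \cite{CI}, and \cite{BGIY1,BGIY2} for recent work on small gaps. The answer is not always axisymmetric. Computations show that spiral modes come first under strong counter-rotation \cite{KGD}, and that some Rayleigh-stable TC flows have non-axisymmetric instabilities \cite{De}.

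For a linearly stable flow, the \emph{transition threshold} is the smallest $\beta$ such that perturbations of size $\nu^\beta$ obey the stability estimates of the linear theory \cite{BGM-bams}. For 3D plane Couette flow see \cite{BGM,WZ,CWZ}. For 2D shear flows between no-slip walls see \cite{CLWZ,LSZ}. For plane Couette flow with a Coriolis force and no walls, Huang, Sun and Xu \cite{HSX} obtained $\beta\le2$ in the marginal case that corresponds to $A=0$.

For TC flow, An, He and Li \cite{AHL} proved enhanced dissipation and $\beta\le\frac12$ in two dimensions, with the vorticity prescribed on the walls; see also \cite{LWW}. Their paper is our starting point. We know of no earlier proof that a TC flow in a fixed annulus is stable to all 3D perturbations as $\nu/|B|\to0$.

\subsection{Main theorems}
Let $u=v-U$, let $\PP$ be the Leray projection, and let $\cL$ be the linearized operator. Initial data are always divergence free and belong to $H^1_0(\mathcal D)$. Averages are taken on cylindrical components. We write $u_=$ for the average in $\theta$, and
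\[
u_{\ne}=u-u_=,\qquad u_==\um+\us e_\theta ,
\]
where $\um$ is the meridional part. We write $u^\circ$ for $u$ minus its average in both $\theta$ and $z$.

The first result is linear.

\begin{theorem}\label{T1}
There are $c_0,\nu_0,C>0$ such that, if $0<\nu\le\nu_0$ and $|A|\le c_0\nu^{2/3}$, then
\[
\|e^{t\cL}u_{\ne}\|_{L^2}\le C\nu^{-1/4}e^{-c_0\nu^{1/3}t}\|u_{\ne}\|_{H^1}\qquad(t\ge0).
\]
Every eigenfunction of $\cL$ whose eigenvalue satisfies $\Re\lambda\ge-c_0\nu^{1/3}$ is axisymmetric.
\end{theorem}

In this band, the 3D stability boundary thus coincides with the axisymmetric one. The second result is nonlinear and holds at every fixed Taylor number, whether or not $U$ is stable.

\begin{theorem}\label{T2}
For every $M\ge1$ there are $\nu_M,C_M>0$ with the following property. If $0<\nu\le\nu_M$, $|T|\le M$ and
\[
\nu^{-1}\|\um(0)\|_{H^1}+\nu^{-2}\|\us(0)\|_{H^1}+\nu^{-2}\|u_{\ne}(0)\|_{H^1}\le M,
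\]
then \eqref{NS} has a global strong solution. For all $t\ge0$ it satisfies $\nu^{-1}\|\um(t)\|_{H^1}+\nu^{-2}\|\us(t)\|_{H^1}\le C_M$ and
\begin{equation}\label{axi}
\|u_{\ne}(t)\|_{L^2}+\nu^{1/2}\|u_{\ne}(t)\|_{H^1}\le C\nu^{-1/4}e^{-c_0\nu^{1/3}t}\|u_{\ne}(0)\|_{H^1}.
\end{equation}
\end{theorem}

\begin{corollary}\label{C}
If $|T|\le M$ and $\nu$ is small in terms of $M$, then the conclusions of Theorem \ref{T1} hold for the linearization at \emph{every} axisymmetric steady solution. In particular, no Taylor vortex has a wavy instability.
\end{corollary}

To state the threshold, we introduce the operator that governs the axisymmetric modes as $\nu\to0$. It acts on an axisymmetric meridional divergence-free field $V$ and a scalar $G(r,z)$, both vanishing on the walls:
\[
\cM_T(V,G)=\big(\PP(\Delta V+2r^{-3}Ge_r),\ \Delta_*G+2TrV_r\big),\qquad \Delta_*=\partial_r^2-\tfrac1r\partial_r+\partial_z^2 .
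\]
The \emph{critical Taylor number} $T_c$ is the infimum of those $T>0$ for which $\cM_T$ has an eigenvalue with $\Re\lambda\ge0$. It is positive, because $\cM_0$ is triangular and stable. It is finite by the positivity argument of \cite{Ve,Yu}, although we do not use this.

\begin{theorem}\label{T3}
Let $0\le T_0<T_c$. There are $\nu_1,\epsilon_0,c,C>0$ such that, if
\[
0<\nu\le\nu_1,\qquad -T_0\nu^2\le A\le c_0\nu^{2/3},\qquad \|u(0)\|_{H^1}\le\epsilon_0\nu^2,
\]
then the solution is global, satisfies \eqref{axi}, and obeys
\begin{align}
\|u(t)\|_{H^1}&\le C\nu^{-1}e^{-c\nu t}\|u(0)\|_{H^1},\label{st1}\\
\|u^\circ(t)\|_{H^1}&\le C\nu^{-1}e^{-c\nu t}\|u^\circ(0)\|_{H^1}.\label{st2}
\end{align}
\end{theorem}

\begin{theorem}\label{T4}
Let $0<\beta<2$, $\eta>0$, and $M,N,j\ge1$ with $j$ an integer. For all small $\nu$ and all $|T|\le M$, there is a smooth axisymmetric solution with
\[
\|u(0)\|_{H^j}\le C\nu^\beta,\qquad \|u^\circ(0)\|_{H^j}\le\nu^N,\qquad \|u^\circ(t_*)\|_{L^2}\ge\nu^{\beta/2+\eta}
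\]
at some time $t_*\le C\nu^{-\beta/2}|\log\nu|$.
\end{theorem}

So \eqref{st2} fails by an arbitrarily large power of $\nu$ for perturbations of size $\nu^\beta$, $\beta<2$, however smooth they are. In this sense \emph{the transition threshold equals $2$} for each fixed $T<T_c$, and in particular on the Rayleigh line.

\begin{remark}
Theorem \ref{T4} describes the formation of Taylor vortices from arbitrarily small noise. It does not assert that they persist. We make no claim outside the band $|A|\le c_0\nu^{2/3}$.
\end{remark}

\subsection{Difficulties, new ingredients and the sketch of the proof}

\subsubsection{Rotational effect and the exponent $2$}
A swirl perturbation of size $\epsilon$ drives a meridional flow of size up to $\epsilon/\nu$. This is the anti-lift-up effect \cite{AB,ROC}; see \cite{MHA} for computations of transient growth in TC flow. The meridional flow transports the swirl appreciably when $\epsilon\approx\nu^2$. The natural sizes are thus $\um\sim\nu$ and $\us\sim\nu^2$.

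\subsubsection{Comparison with the 2D problem}
In two dimensions the linearized vorticity is a passive scalar. In three dimensions it is stretched, and viscosity couples its components through the curvature. At $A=0$, however, the pair $w=\omega_z$, $q=r\omega_r$ solves a triangular system of scalar equations. The same structure underlies Zeldovich's anti-dynamo theorem \cite{Ze}. We combine it with the identity
\[
rw\,e_r-q\,e_z=\nabla(ru_\theta)-\partial_\theta u .
\]
The two terms on the right are orthogonal, so $(w,q)$ controls both $\partial_\theta u$ and $\nabla u_\theta$, uniformly in the axial wave number.

\subsubsection{Resolvent estimates}
The no-slip condition gives $q=0$ on the walls and two moment conditions on $(w,q)$. Following Chen, Li, Wei and Zhang \cite{CLWZ}, we split $w$ into a Dirichlet part and two Airy boundary layers. The Dirichlet part is handled by a version of the resolvent estimates of \cite{AHL}. The layers are determined from the moment conditions by Romanov's bound for the Airy function \cite{Ro}.

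\subsubsection{Nonlinear stability}
The resolvent has size $O(\nu^{-2/3})$, and the energy inequality loses $\nu^{-1/2}$ for a gradient. These bounds alone cannot absorb transport by a meridional flow of size $\nu$. Our estimates show that only the azimuthal component of the force costs $\nu^{-2/3}$. That component of the transport term involves only $\nabla u_\theta$, which is better controlled. Meridional transport then carries a small factor $\nu^{1/24}$, whatever the size of $\um/\nu$.

\section{\textbf{Derivation of the perturbative equation}}

We replace $\theta$ by $\theta-At$. This changes neither the norms nor the real parts of eigenvalues. With $\partial_\theta$ acting on cylindrical components, the perturbation satisfies
\begin{equation}\label{pert}
\partial_tu=\cL u-\PP(u\cdot\nabla u),\qquad
\cL u=\PP\Big(\nu\Delta u-\frac{\partial_\theta u}{r^2}+\frac{2u_\theta}{r^2}e_r-2Ae_z\times u\Big),
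\end{equation}
with $u=0$ on the walls. We use the following standard facts. The operator $\cL$ has compact resolvent and generates an analytic semigroup. The Stokes estimate $\|u\|_{H^2}\le C\|\PP\Delta u\|_{L^2}$ holds. Strong solutions exist as long as their $H^1$ norm stays bounded.

The notation $X\lesssim Y$ means $X\le CY$ with $C$ independent of $\nu$, $A$, the wave numbers and the spectral parameter. We always assume that $\nu$ is small.

Consider a mode $e^{im\theta+ikz}$ with $m\in\mathbb Z\setminus\{0\}$ and $k\in\mathbb R$. Put
\[
\gamma=\lambda+\frac{im}{r^2},\qquad \kappa^2=k^2+\frac{m^2}{r^2},\qquad K=(m^2+k^2)^{1/2}\approx\kappa ,
\]
\[
Sg=\gamma g-\nu\Big(g''+\frac{g'}r-\kappa^2g\Big).
\]
In this section and the next, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2((1,R),r\,dr)$. For $A=0$ the resolvent equation is
\begin{equation}\label{res}
\gamma u-2r^{-2}u_\theta e_r-\nu\Delta u+\nabla p=f,\qquad \dv u=0,\qquad u|_{r=1,R}=0 .
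\end{equation}
The force $f$ need not be divergence free. With $\omega=\curl u$, define
\begin{gather*}
w=\omega_z=\tfrac1r(ru_\theta)'-\tfrac{im}ru_r,\qquad q=r\omega_r=imu_z-ikru_\theta,\\
F_1=\tfrac1r(rf_\theta)'-\tfrac{im}rf_r,\qquad F_2=imf_z-ikrf_\theta .
\end{gather*}

\begin{lemma}\label{structure}
Let $f\in L^2$ and let $u\in H^2$ solve \eqref{res}. Then
\begin{gather}
rw\,e_r-q\,e_z=\nabla(ru_\theta)-imu,\label{helm}\\
Sw=F_1,\qquad Sq=F_2+2i\nu kw,\qquad q|_{r=1,R}=0.\label{tri}
\end{gather}
If $(rh')'=r\kappa^2h$ and $H=rh'$, then
\begin{equation}\label{mom}
\int_1^R(Hw+ikhq)\,r\,dr=0 .
\end{equation}
\end{lemma}

\begin{proof}
The three components of \eqref{helm} follow from the definitions of $w$ and $q$. Using \eqref{helm}, we rewrite \eqref{res} as
\[
\lambda u+r^{-2}(qe_z-rwe_r)-\nu\Delta u+\nabla(p+u_\theta/r)=f .
\]
The axial component of the curl of this equation is $Sw=F_1$. The radial component, multiplied by $r$, is $\gamma q-\nu r(\Delta\omega)_r=F_2$. Since $q=x_1\omega_1+x_2\omega_2$ and $\dv\omega=0$, we have $\Delta q=r(\Delta\omega)_r-2ikw$. This gives \eqref{tri}.

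For \eqref{mom}, integrate by parts and use $(ru_r)'=-imu_\theta-ikru_z$:
\begin{align*}
\int_1^RHw\,r\,dr&=\int_1^R\big(-H'ru_\theta+imh(ru_r)'\big)dr\\
&=\int_1^Rkh(mu_z-kru_\theta)\,r\,dr=-\int_1^Rikhq\,r\,dr.\qedhere
\end{align*}
\end{proof}

\section{\textbf{Resolvent estimates}}

The scales of the problem are
\[
d=(\nu/|m|)^{1/3},\qquad \mu=|m|d=\nu/d^2,\qquad \ell=\min(d,K^{-1})\le\nu^{1/3}.
\]
For $\phi\in H_0^1(1,R)$ let $\|\phi\|_\ell=\|\phi'\|+\ell^{-1}\|\phi\|$, and let $\|\cdot\|_*$ be the dual norm. Write $r_1=1$ and $r_2=R$. Then
\begin{equation}\label{dual}
\|g\|_*\le\ell\|g\|,\qquad \|\tfrac1r(rg)'\|_*\le\|g\|,\qquad \|g\|_*\lesssim\|(r-r_j)g\|,
\end{equation}
where the last bound is Hardy's inequality.

\subsection{Coercive estimates for the scalar operator}

\begin{lemma}\label{scalar}
There is $c_1\in(0,1)$ such that $S:H^1_0\to H^{-1}$ is invertible for $\Re\lambda\ge-c_1\mu$. Its inverse satisfies
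\[
\|S^{-1}g\|\lesssim\nu^{-1}\ell\,\|g\|_* .
\]
\end{lemma}

\begin{proof}
Let $S\phi=g$ with $\phi\in H_0^1$. The real part of $\langle g,\phi\rangle$ gives
\begin{equation}\label{re}
\nu\|\phi'\|^2+\nu\|\kappa\phi\|^2\le\|g\|_*\|\phi\|_\ell+c_1\mu\|\phi\|^2 .
\end{equation}
Let $\rho=\max(-1,\min(1,\Im\gamma/\mu))$, so that $|\rho'|\le2/d$. The imaginary part of $\langle g,\rho\phi\rangle$ gives
\[
\int\rho\,\Im\gamma\,|\phi|^2r\,dr\lesssim\|g\|_*\|\phi\|_\ell+\nu d^{-1}\|\phi\|\|\phi'\| .
\]
The set $\{|\Im\gamma|\le\mu\}$ has length at most $R^3d$, and $\|\phi\|_{L^\infty}^2\le2\|\phi\|\|\phi'\|$. Since $\mu d=\nu/d$, we get
\[
\mu\|\phi\|^2\lesssim\|g\|_*\|\phi\|_\ell+\nu d^{-1}\|\phi\|\|\phi'\|,
\]
and hence $\mu\|\phi\|^2\lesssim\|g\|_*\|\phi\|_\ell+\nu\|\phi'\|^2$. For small $c_1$, this and \eqref{re} yield $\nu\|\phi\|_\ell^2\lesssim\|g\|_*\|\phi\|_\ell$. The estimate follows, and invertibility follows from the Fredholm alternative.
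\end{proof}

From now on $S^{-1}$ denotes this Dirichlet inverse. We decrease $c_1$ so that $c_1R^2\le\delta_0$, with $\delta_0$ from Lemma \ref{airy}.

\subsection{Boundary layers}
Let $h_j$ and $H_j=rh_j'$ be the weights of Lemma \ref{weights}. Thus $H_j$ equals $1$ at $r_j$ and $0$ at the other wall.

\begin{lemma}\label{layer}
Let $\Re\lambda\ge-c_1\mu$ and $|\lambda|\le20|m|$. For $j=1,2$ there is a smooth function $b_j$, nonzero at $r_j$ and zero at the other wall, such that
\begin{gather}
\|b_j\|_{L^1}\lesssim1,\qquad \|b_j\|\lesssim\nu^{-1/4}K^{1/2},\qquad \|Sb_j\|_*\lesssim\nu^{3/4}K^{1/2},\label{b1}\\
|\langle b_j,H_j\rangle|\gtrsim1,\qquad |\langle b_j,H_i\rangle|\lesssim\nu^{1/3}\quad(i\ne j).\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
Let $y=|r-r_j|$ and $\alpha=\gamma(r_j)+\nu\kappa(r_j)^2$. Let $s$ be the derivative of $\Im\gamma$ with respect to $y$ at $y=0$, so that $|s|=2|m|/r_j^3$. Suppose that $s>0$; in the other case we conjugate the construction. Put
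\[
d_j=(\nu/s)^{1/3},\qquad \zeta=-id_j^2\alpha/\nu,\qquad \ell_j=d_j(1+|\zeta|)^{-1/2}.
\]
Then $d_j\approx d$ and $\Im\zeta\le c_1R^2\le\delta_0$. Moreover $\ell_j^{-2}\approx d^{-2}+|\alpha|/\nu$. We have $\Re\alpha/\nu\ge\kappa(r_j)^2-c_1d^{-2}$ and $|\alpha|/\nu\lesssim|m|/\nu+K^2\lesssim K^2/\nu$. Therefore
\begin{equation}\label{ellj}
\nu^{1/2}K^{-1}\lesssim\ell_j\lesssim\ell .
\end{equation}

With $\mathcal A$ from Lemma \ref{airy}, let $E(y)=\mathcal A(\zeta+y/d_j)/\mathcal A(\zeta)$ and $\Phi=-E'$. The Airy equation gives $\nu\Phi''=(\alpha+isy)\Phi$. By Lemmas \ref{airy} and \ref{profile}, $\Phi(0)\ne0$ and
\begin{equation}\label{E}
|E(y)|\le e^{-cy/\ell_j},\qquad |\Phi(y)|\lesssim\ell_j^{-1}e^{-cy/\ell_j}.
\end{equation}
Define $b_j=\chi\Phi/r$, where $\chi=1-y/(R-1)$. The first two bounds in \eqref{b1} follow from \eqref{ellj} and \eqref{E}. Next,
\[
Sb_j=\frac\chi r\,(\gamma+\nu\kappa^2-\alpha-isy)\Phi+\nu(a_1\Phi'+a_0\Phi),
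\]
where $a_0,a_1$ are smooth and depend only on $R$ and $j$. The factor in parentheses in the first term is $O(|m|y^2+\nu m^2y)$. We apply Hardy's inequality to that term and integrate by parts in $a_1\Phi'$. This gives
\[
\|Sb_j\|_*\lesssim(|m|\ell_j^3+\nu m^2\ell_j^2+\nu)\,\ell_j^{-1/2}\lesssim\nu\ell_j^{-1/2}\lesssim\nu^{3/4}K^{1/2}.
\]

For the diagonal moment, an integration by parts gives
\[
\langle b_j,H_j\rangle=1+\int_0^{R-1}\partial_y(\chi H_j)\,E\,dy .
\]
By Lemma \ref{weights}, $-\partial_y(\chi H_j)\,dy$ is a probability measure with density at most $CK\le C'/\ell_j$. At least half of its mass therefore lies in $y\ge\ell_j/(2C')$. By the first bound in \eqref{E}, the integral has modulus at most $\frac12+\frac12e^{-c/(2C')}<1$. This proves the first part of \eqref{b2}. For $i\ne j$ we have $H_i\lesssim y$, so $|\langle b_j,H_i\rangle|\lesssim\ell_j\lesssim\nu^{1/3}$.
\end{proof}

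\subsection{Resolvent estimates with the no-slip condition}
Let $\nabla u_\theta$ denote the gradient of the scalar $u_\theta$, and put
\[
[u]=|m|\,\|u\|+\nu^{1/4}\|\nabla u_\theta\| .
\]

\begin{proposition}\label{key}
If $\Re\lambda\ge-c_1\mu$ and $|\lambda|\le20|m|$, then every solution of \eqref{res} satisfies
\[
[u]\lesssim Z:=\|S^{-1}F_1\|+\|S^{-1}F_2\| .
\]
\end{proposition}

\begin{proof}
Choose $\beta_1,\beta_2\in\mathbb C$ so that $w^{\rm b}=\beta_1b_1+\beta_2b_2$ has the same boundary values as $w$. Let $\mathsf b=K^{1/2}(|\beta_1|+|\beta_2|)$. By \eqref{tri},
\[
w^{\rm i}:=w-w^{\rm b}=S^{-1}(F_1-Sw^{\rm b}),\qquad q=S^{-1}F_2+2i\nu kS^{-1}w .
\]
Lemma \ref{scalar}, \eqref{b1} and $\ell\le\nu^{1/3}$ give
\[
\|w^{\rm i}\|\lesssim Z+\nu^{1/12}\mathsf b,\qquad \|w\|\lesssim Z+\nu^{-1/4}\mathsf b .
\]
Since $|k|\ell^2\le\nu^{1/3}$, they also give
\[
\|q\|\lesssim Z+|k|\ell^2\|w\|\lesssim Z+\nu^{1/12}\mathsf b .
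\]
Now use \eqref{mom} with $h=h_j$. By \eqref{b2} and the bound $\|H_j\|+\|kh_j\|\lesssim K^{-1/2}$,
\[
|\beta_j|\lesssim\nu^{1/3}(|\beta_1|+|\beta_2|)+K^{-1/2}(\|w^{\rm i}\|+\|q\|).
\]
Thus $\mathsf b\lesssim Z+\nu^{1/12}\mathsf b$, and so $\mathsf b\lesssim Z$. Consequently,
\begin{equation}\label{wq}
\|w^{\rm i}\|+\|q\|+K^{1/2}\|w^{\rm b}\|_{L^1}+\nu^{1/4}\|w\|\lesssim Z .
\end{equation}

It remains to recover the velocity. The field $u$ is orthogonal to gradients, so \eqref{helm} gives
\[
\|\nabla(ru_\theta)\|\le\|rw\|+\|q\|,\qquad |m|\,\|u\|^2\le|\langle rw,u_r\rangle|+\|q\|\|u\| .
\]
Incompressibility gives $\|(ru_r)'\|\lesssim K\|u\|$, and therefore $\|u_r\|_{L^\infty}\lesssim K^{1/2}\|u\|$. Hence
\[
|m|\,\|u\|\lesssim\|w^{\rm i}\|+K^{1/2}\|w^{\rm b}\|_{L^1}+\|q\|.
\]
The result follows from \eqref{wq}.
\end{proof}

We now allow all $\lambda$ in a half-plane and restore $A$. Put
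\[
\sigma=c_1\nu^{1/3},\qquad a_m=\nu^{-1/3}\min(|m|,\nu^{-1/2})^{1/3}.
\]
We will use the elementary bounds
\begin{equation}\label{am}
\max\big(\nu^{-1/3},\,\min(|m|,\nu^{-1/2}),\,|m|\ell^2/\nu\big)\le a_m\le\min\big(\nu^{-1/2},\nu^{-1/3}|m|^{1/3}\big).
\end{equation}

\begin{proposition}\label{resolvent}
There is $c_0\in(0,c_1]$ with the following property. If $|A|\le c_0\nu^{2/3}$, then on each mode with $m\ne0$ the operator $\cL$ has no spectrum in $\Re\lambda\ge-\sigma$. In this half-plane,
\begin{equation}\label{R1}
[(\lambda-\cL)^{-1}\PP f]\lesssim a_m\|f\|+\nu^{-2/3}\|f_\theta\| .
\end{equation}
For divergence-free $u_0\in H^1_0$ in this mode,
\begin{equation}\label{R2}
\int_{\mathbb R}[(-\sigma+i\xi-\cL)^{-1}u_0]^2\,d\xi\lesssim\nu^{-1/2}\|u_0\|_{H^1}^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Case $A=0$, $|\lambda|\le20|m|$.} By Lemma \ref{scalar} and \eqref{dual},
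\[
Z\lesssim\nu^{-1}\ell\,\big(\ell|m|\,\|f\|+\|f_\theta\|\big).
\]
So \eqref{R1} follows from Proposition \ref{key} and \eqref{am}.

For $f=u_0$ we have $\|F_1\|+\|F_2\|\lesssim\|u_0\|_{H^1}$. Write $S_\lambda$ to show the dependence on $\lambda$. The resolvent identity and the bound $\|S_\lambda^{-1}g\|\lesssim\mu^{-1}\|g\|$ give
\[
\|S_\lambda^{-1}g\|\lesssim\|S_{\lambda+2\mu}^{-1}g\|.
\]
The function $S_{\lambda+2\mu}^{-1}g$ is the Laplace transform of a contraction semigroup applied to $g$, evaluated on a line with real part at least $\mu$. By Plancherel's theorem, its squared norm has $\xi$-integral at most $\pi\mu^{-1}\|g\|^2$. This range of $\lambda$ thus contributes $O(\nu^{-1/3}\|u_0\|_{H^1}^2)$ to \eqref{R2}.

\emph{Case $A=0$, $|\lambda|\ge20|m|$.} Here $|\arg\lambda|\le3\pi/4$, so
\[
\big|\lambda\|u\|^2+\nu\|\nabla u\|^2\big|\ge\tfrac13\big(|\lambda|\|u\|^2+\nu\|\nabla u\|^2\big).
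\]
Test \eqref{res} with $u$. The remaining terms on the left contribute at most $3|m|\|u\|^2$, so
\begin{equation}\label{large}
|\lambda|\|u\|^2+\nu\|\nabla u\|^2\lesssim\|f\|\|u\| .
\end{equation}
Hence $[u]\lesssim\nu^{-1/4}\|f\|$, which implies \eqref{R1}.

For $f=u_0$, \eqref{large} gives $|m|\|u\|\lesssim|\lambda|^{-1}\|u_0\|_{H^1}$. The same test applied to $e=u-u_0/\lambda$ gives
\[
|\lambda|\|e\|^2+\nu\|\nabla e\|^2\lesssim|\lambda|^{-1}\big(|m|\|u_0\|\|e\|+\nu\|\nabla u_0\|\|\nabla e\|\big).
\]
Thus $[u]\lesssim\nu^{-1/4}|\lambda|^{-1}\|u_0\|_{H^1}$. Integration in $\xi$ completes the proof of \eqref{R2} for $A=0$.

\emph{Case $A\ne0$.} Include $-2Ae_z\times u$ in the force. By \eqref{R1} for $A=0$, it contributes at most $C\nu^{-2/3}|A|\,\|u\|\le Cc_0[u]$. This is absorbed if $c_0$ is small.

In all cases the a priori bound excludes eigenvalues. Since the resolvent is compact, it excludes all spectrum.
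\end{proof}

\section{\textbf{Enhanced dissipation for the non-zero frequencies}}

Write $u=\sum_mu_m$, where $u_m$ has azimuthal wave number $m$. From now on, $\|\cdot\|$ is the norm of $L^2(\mathcal D)$. On a time interval $[0,t_*]$, we include the exponential weight in the notation:
\[
\|g\|_{L^pL^2}:=\|e^{\sigma t}g\|_{L^p(0,t_*;L^2)},
\]
and similarly for other spatial norms. For $m\ne0$ define
\begin{align*}
\|u\|_{X_m}={}&|m|\big(\|u\|_{L^2L^2}+\|u\|_{L^\infty L^2}+\nu^{1/2}\|\nabla u\|_{L^2L^2}\big)\\
&+\nu^{1/4}\|\nabla u_\theta\|_{L^2L^2}+\nu^{1/2}\|\nabla u\|_{L^\infty L^2}+\nu\|u\|_{L^2H^2},\\
N_m(f)={}&a_m\|f\|_{L^2L^2}+\nu^{-2/3}\|f_\theta\|_{L^2L^2}.
\end{align*}
Put $\|u_{\ne}\|_X^2=\sum_{m\ne0}\|u_m\|_{X_m}^2$.

\begin{proposition}\label{spacetime}
Let $|A|\le c_0\nu^{2/3}$. If $u$ and $f$ have azimuthal wave number $m\ne0$ and $\partial_tu=\cL u+\PP f$, then, uniformly in $t_*$,
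\[
\|u\|_{X_m}\lesssim\nu^{-1/4}\|u(0)\|_{H^1}+N_m(f).
\]
\end{proposition}

\begin{proof}
Call the right side $Q$, and extend $f$ by zero for $t>t_*$. For each $k$, the semigroup decays faster than $e^{-\sigma t}$ by Proposition \ref{resolvent}. We may therefore take the Laplace transform on the line $\Re\lambda=-\sigma$. Plancherel's theorem, \eqref{R1}, \eqref{R2} and summation in $k$ give
\begin{equation}\label{L2}
|m|\|u\|_{L^2L^2}+\nu^{1/4}\|\nabla u_\theta\|_{L^2L^2}\lesssim Q .
\end{equation}

Testing the equation with $m^2e^{2\sigma t}u$ and using \eqref{L2} gives
\[
m^2\|u\|_{L^\infty L^2}^2+\nu m^2\|\nabla u\|_{L^2L^2}^2\lesssim Q^2+m^2\|f\|_{L^2L^2}\|u\|_{L^2L^2}.
\]
If $|m|\le\nu^{-1/2}$, the last term is $O(Q^2)$ by \eqref{am} and \eqref{L2}. Otherwise $a_m=\nu^{-1/2}$. Since $|m|\|u\|\lesssim\|\nabla u\|$, the last term is then at most $CQ\,\nu^{1/2}|m|\|\nabla u\|_{L^2L^2}$, and Young's inequality applies.

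Finally, testing with $-\nu e^{2\sigma t}\PP\Delta u$ gives
\begin{multline*}
\nu\|\nabla u\|_{L^\infty L^2}^2+\nu^2\|\PP\Delta u\|_{L^2L^2}^2\\
\lesssim\nu\|u(0)\|_{H^1}^2+\nu\|\nabla u\|_{L^2L^2}^2+m^2\|u\|_{L^2L^2}^2+\|f\|_{L^2L^2}^2\lesssim Q^2 .
\end{multline*}
The Stokes estimate finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $f=0$ in Proposition \ref{spacetime} and sum over $m\neq0$. The statement about eigenfunctions follows from Proposition \ref{resolvent}.
\end{proof}

\section{\textbf{Space-time estimates for the zero frequency}}

Let $\bar f=-(u_{\ne}\cdot\nabla u_{\ne})_=$. Averaging \eqref{pert} in $\theta$ gives
\begin{equation}\label{zero}
\begin{aligned}
&\partial_t\um+\um\cdot\nabla\um-\nu\Delta\um+\nabla p=\Big(2(A+r^{-2})\us+\frac{(\us)^2}r\Big)e_r+\bar f^{\rm m},\\
&(\partial_t+\um\cdot\nabla-\nu\Delta_*)(r\us)=-2Ar\um_r+r\bar f_\theta .
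\end{aligned}
\end{equation}
Set $\tau=\nu t$, $\um=\nu V$, $r\us=\nu^2G$ and $\cU=(V,G)$. With the projection $\PP$ understood in the first component, \eqref{zero} becomes
\begin{equation}\label{scaled}
\partial_\tau\cU+V\cdot\nabla\cU=\cM_T\cU+F,
\end{equation}
where
\begin{equation}\label{F}
F=(F^V,F^G)=\Big(\nu^2\,\frac{G^2-2Tr^2G}{r^3}\,e_r+\nu^{-2}\bar f^{\rm m},\ \nu^{-3}r\bar f_\theta\Big).
\end{equation}
Since $r\ge1$, two-dimensional Sobolev inequalities apply on the section $\Sigma=(1,R)\times\mathbb R/L\mathbb Z$. Integration by parts gives, for $G$ vanishing on the walls,
\begin{equation}\label{diss}
\Re\langle\Delta_*G,G\rangle=-\|\nabla G\|^2,\qquad \Re\langle\Delta_*G,r^{-4}G\rangle=-\|\nabla(r^{-2}G)\|^2 .
\end{equation}

\subsection{Bounds at an arbitrary Taylor number}
The next lemma is of the same kind as the a priori bounds for B\'enard convection in \cite{FMT}. We use Hopf's background method.

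\begin{lemma}\label{apriori}
Let $\cU$ be a strong solution of \eqref{scaled} with a given force $F$. Suppose that $|T|\le M$, $\|\cU(0)\|_{H^1}\le M$, and $\int_I\|F\|^2d\tau\le M^2$ on every time interval $I$ of length at most one. Then $\|\cU(\tau)\|_{H^1}\le M_1$, where $M_1$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $\chi_\delta(r)$ vanish on the walls and equal $1$ at distance at least $\delta$ from them, with $0\le\chi_\delta\le1$ and $|\chi_\delta'|\lesssim\delta^{-1}$. Put $g=Tr^2\chi_\delta$ and $\tilde G=G-g$. Then
\[
(\partial_\tau+V\cdot\nabla-\Delta_*)\tilde G=(2Tr-g')V_r+\Delta_*g+F^G .
\]
The coefficient $2Tr-g'$ is $O(M/\delta)$ and is supported within distance $\delta$ of the walls. Hardy's inequality thus gives
\[
|\langle(2Tr-g')V_r,\tilde G\rangle|\lesssim M\delta\|\nabla V\|\|\nabla\tilde G\|.
\]
By \eqref{diss} and Poincar\'e's inequality,
\begin{align*}
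\tfrac d{d\tau}\|\tilde G\|^2+\|\nabla\tilde G\|^2&\le CM^2\delta^2\|\nabla V\|^2+C_{M,\delta}+C\|F\|^2,\\
\tfrac d{d\tau}\|V\|^2+\|\nabla V\|^2&\le C_*\|\nabla\tilde G\|^2+C_M+C\|F\|^2,
\end{align*}
with $C_*$ independent of $M$ and $\delta$. Add $2C_*$ times the first inequality to the second, and choose $\delta$ so that $2C_*CM^2\delta^2\le\frac12$. Gronwall's lemma then bounds $\|\cU(\tau)\|^2$ and $\int_I\|\nabla\cU\|^2d\tau$ in terms of $M$.

Next, test \eqref{scaled} with $(-\PP\Delta V,-\Delta G)$. Ladyzhenskaya's inequality gives
\[
\tfrac d{d\tau}\|\nabla\cU\|^2\le C\|\cU\|^2\|\nabla\cU\|^4+C_M\|\nabla\cU\|^2+C\|F\|^2 .
\]
The ordinary Gronwall lemma for $\tau\le1$, and the uniform Gronwall lemma \cite{Te} for $\tau\geq1$, give the result.
\end{proof}

\subsection{Decay below the critical Taylor number}
Put
\[
\Lambda=\max(1,|T|)^{1/2},\qquad \cW=(V,G/\Lambda),\qquad F_\Lambda=(F^V,F^G/\Lambda).
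\]
For a small $c>0$, let $\|\cW\|_{Y_i}$ be the norm of $e^{c\tau}\cW$ in $L^\infty_\tau H^i\cap L^2_\tau H^{i+1}$, for $i=0,1$. Define
\[
\|\cW\|_Y=\Lambda\|\cW\|_{Y_0}+\|\cW\|_{Y_1}.
\]

\begin{lemma}\label{sub}
Let $0\le T_0<T_c$. There are $c,C>0$ such that, for all $T\le T_0$, the solutions of $\partial_\tau\cU=\cM_T\cU+F$ satisfy
\[
\|\cW\|_Y\le C\Lambda\big(\|\cW(0)\|_{H^1}+\|e^{c\tau}F_\Lambda\|_{L^2_\tau L^2}\big).
\]
For $T\le-1$, the constant $C$ is independent of $T_0$.
\end{lemma}

\begin{proof}
For $T<0$, the coupling terms cancel in the energy $\|V\|^2+|T|^{-1}\|r^{-2}G\|^2$. By \eqref{diss}, this energy is dissipated by $\|\nabla V\|^2+|T|^{-1}\|\nabla(r^{-2}G)\|^2$. So $\cM_T$ is stable for $T<0$, as in \cite{Sy}. For $T\le-1$ the same computation gives
\begin{equation}\label{Y0}
\|\cW\|_{Y_0}\lesssim\|\cW(0)\|+\|e^{c\tau}F_\Lambda\|_{L^2_\tau L^2}.
\end{equation}
For $T\in[-1,T_0]$, the analytic semigroups $e^{\tau\cM_T}$ decay exponentially. The decay is uniform, because $T$ enters through a bounded perturbation and the interval is compact. Duhamel's formula and the energy inequality then give \eqref{Y0}, with constants depending on $T_0$.

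Finally, the coupling terms in the system for $\cW$ are bounded by $C\Lambda|\cW|$. Treat them as a force in the Stokes and heat equations and use \eqref{Y0}. This bounds $\|\cW\|_{Y_1}$.
\end{proof}

\section{\textbf{Nonlinear stability}}

For $m\ne0$, equation \eqref{pert} reads
\[
\partial_tu_m=\cL u_m-\PP f_m-\PP(u_{\ne}\cdot\nabla u_{\ne})_m,\qquad f_m=u_=\cdot\nabla u_m+u_m\cdot\nabla u_= .
\]
We estimate the two forces separately.

\begin{lemma}\label{coupling}
Suppose that on $[0,t_*]$
\begin{equation}\label{hyp}
\|\um\|_{H^1}\le M_2\nu,\qquad \|\us\|_{H^1}\le M_2\nu^{4/3}.
\end{equation}
Then $N_m(f_m)\lesssim M_2\nu^{1/24}\|u_m\|_{X_m}$.
\end{lemma}

\begin{proof}
From $(a\cdot\nabla b)_\theta=a\cdot\nabla b_\theta+a_\theta b_r/r$ we obtain
\begin{align*}
|f_m|&\lesssim|u_=||\nabla u_m|+|\nabla u_=||u_m|,\\
|f_{m,\theta}|&\lesssim|u_=|\big(|\nabla u_{m,\theta}|+|u_m|\big)+|\nabla\us||u_m| .
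\end{align*}
On $\Sigma$, the Sobolev, Gagliardo-Nirenberg and Agmon inequalities give
\[
\|u_=g\|\lesssim\|u_=\|_{H^1}\|g\|^{17/18}\|g\|_{H^1}^{1/18},\qquad \|u_m\|_{L^\infty}\lesssim\|u_m\|^{1/2}\|u_m\|_{H^2}^{1/2}.
\]
Using H\"older's inequality in time and the definition of $X_m$, we find
\begin{align*}
\|f_m\|_{L^2L^2}&\lesssim M_2\nu\big(\nu^{-19/36}|m|^{-17/18}+\nu^{-1/2}|m|^{-1/2}\big)\|u_m\|_{X_m},\\
\|f_{m,\theta}\|_{L^2L^2}&\lesssim M_2\big(\nu\cdot\nu^{-7/24}+\nu^{4/3}\cdot\nu^{-1/2}\big)\|u_m\|_{X_m}.
\end{align*}
Multiply the first line by $a_m\le\nu^{-1/3}|m|^{1/3}$ and the second by $\nu^{-2/3}$. The resulting powers are $\nu^{5/36}$, $\nu^{1/6}$, $\nu^{1/24}$ and $\nu^{1/6}$.
\end{proof}

\begin{lemma}\label{quad}
We have $\|u_{\ne}\cdot\nabla u_{\ne}\|_{L^2L^2}\lesssim\nu^{-1}\|u_{\ne}\|_X^2$.
\end{lemma}

\begin{proof}
Ladyzhenskaya's inequality on $\Sigma$ gives
\[
\|u_m\|_{L^4L^4}\lesssim\nu^{-1/4}|m|^{-1}\|u_m\|_{X_m},\qquad \|\nabla u_m\|_{L^4L^4}\lesssim\nu^{-3/4}\|u_m\|_{X_m}.
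\]
The first sequence is in $\ell^1_m$ by the Cauchy-Schwarz inequality, and the second is in $\ell^2_m$. The claim follows from Young's convolution inequality.
\end{proof}

\begin{proposition}\label{nonzero}
Let $|A|\le c_0\nu^{2/3}$ and $\epsilon_{\ne}:=\nu^{-2}\|u_{\ne}(0)\|_{H^1}\le M$. Assume \eqref{hyp}, and let $\nu$ be small in terms of $M$ and $M_2$. Then on $[0,t_*]$
\begin{equation}\label{Xb}
\|u_{\ne}\|_X\lesssim\nu^{-1/4}\|u_{\ne}(0)\|_{H^1},\qquad
\|e^{\sigma\tau/\nu}\,\nu^{-3}\bar f\|_{L^2_\tau L^2}\lesssim\epsilon_{\ne}^2,
\end{equation}
with constants independent of $M$ and $M_2$.
\end{proposition}

\begin{proof}
A strong solution has $u\cdot\nabla u\in L^2L^2$ on compact time intervals. By Proposition \ref{spacetime}, $\|u_{\ne}\|_X$ is then finite, and it is continuous in $t_*$. Since $N_m(g)\lesssim\nu^{-2/3}\|g\|_{L^2L^2}$, the same proposition and the two preceding lemmas give
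\[
\|u_{\ne}\|_X\lesssim\nu^{7/4}\epsilon_{\ne}+M_2\nu^{1/24}\|u_{\ne}\|_X+\nu^{-5/3}\|u_{\ne}\|_X^2 .
\]
As $\nu^{7/4-5/3}M$ is small, a continuity argument yields $\|u_{\ne}\|_X\lesssim\nu^{7/4}\epsilon_{\ne}$. This is the first bound. For the second, Lemma \ref{quad} and $d\tau=\nu\,dt$ give the estimate $\nu^{-3}\cdot\nu^{1/2}\cdot\nu^{-1}\cdot\nu^{7/2}\epsilon_{\ne}^2=\epsilon_{\ne}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $M'=C'M^2$, with $C'$ large and independent of $M$. Let $M_1\ge M'$ be the constant of Lemma \ref{apriori} for $M'$. Consider a time interval on which $\|\cU\|_{H^1}\le2M_1$. There \eqref{hyp} holds with $M_2=CM_1$, so Proposition \ref{nonzero} applies for small $\nu$.

The term in \eqref{F} that carries the factor $\nu^2$ has $L^2$ norm at most $1$ for small $\nu$. By \eqref{Xb}, the other terms are $O(M^2)$ in $L^2_\tau L^2$. Lemma \ref{apriori} therefore improves the bound to $\|\cU\|_{H^1}\le M_1$. By continuity, this bound and \eqref{Xb} hold throughout the interval of existence. The $H^1$ norm of $u$ stays bounded, so the solution is global. The first bound in \eqref{Xb} contains \eqref{axi}.
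\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
An axisymmetric steady state solves \eqref{scaled} with $\bar f=0$. Since $\Delta_*r^2=0$, we have $(V\cdot\nabla-\Delta_*)(G-Tr^2)=0$. The maximum principle gives $|G|\le R^2M$. Testing the two equations with $V$ and $G$ then gives $\|\cU\|_{H^1}\le C_M$, so \eqref{hyp} holds.

The linearized equation at this state is $\partial_tu_m=\cL u_m-\PP f_m$. Proposition \ref{spacetime} and Lemma \ref{coupling} give $\|u_m\|_{X_m}\lesssim\nu^{-1/4}\|u_m(0)\|_{H^1}$, uniformly in $t_*$. This proves the decay estimate and excludes non-axisymmetric eigenvalues with $\Re\lambda\ge-\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We have $\Lambda\lesssim\nu^{-2/3}$. Put $\epsilon=\nu^{-2}\|u(0)\|_{H^1}\le\epsilon_0$, and consider a time interval on which $\|\cW\|_Y\le1$. There \eqref{hyp} holds with $M_2\lesssim1$, and hence so does \eqref{Xb}.

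Apply Lemma \ref{sub} to \eqref{scaled}. Since $\Lambda\nu\le1$, the initial data contribute $O(\epsilon)$, and the terms containing $\bar f$ contribute $O(\epsilon_{\ne}^2)$. By Ladyzhenskaya's inequality, the transport term contributes
\[
\Lambda\|e^{c\tau}V\cdot\nabla\cW\|_{L^2_\tau L^2}\lesssim\Lambda\|\cW\|_{Y_0}\|\cW\|_{Y_1}\le\|\cW\|_Y^2 .
\]
The terms in \eqref{F} that carry the factor $\nu^2$ contribute at most
\[
C\nu^2\Lambda^3\|\cW\|_{Y_0}^2+C\nu^2\Lambda^4\|\cW\|_{Y_0}.
\]
Therefore
\begin{equation}\label{boot}
\|\cW\|_Y\lesssim\epsilon+\epsilon_{\ne}^2+\|\cW\|_Y^2+\nu^2\Lambda^3\|\cW\|_Y .
\end{equation}
If $T\le-1$, then $\nu^2\Lambda^3\le c_0^{3/2}$, and we absorb the last term by decreasing $c_0$ independently of $T_0$. If $-1\le T\le T_0$, we absorb it by taking $\nu$ small. For small $\epsilon_0$, a continuity argument now gives global existence and $\|\cW\|_Y\lesssim\epsilon$. Returning to the original variables and using \eqref{axi}, we obtain \eqref{st1}.

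For \eqref{st2}, note that $\cM_T$ commutes with the average in $z$. Products of $z$-independent functions do not contribute to the equation for $\cW^\circ$. So the proof of \eqref{boot} also gives
\[
\|\cW^\circ\|_Y\lesssim\nu^{-2}\|u^\circ(0)\|_{H^1}+\epsilon_{\ne}^2+\big(\|\cW\|_Y+\nu^2\Lambda^3\big)\|\cW^\circ\|_Y .
\]
Since $\epsilon_{\ne}\lesssim\nu^{-2}\|u^\circ(0)\|_{H^1}$, we get $\|\cW^\circ\|_Y\lesssim\nu^{-2}\|u^\circ(0)\|_{H^1}$. Together with \eqref{axi}, this proves \eqref{st2}.
\end{proof}

\section{\textbf{Instability above the threshold}}

We prove Theorem \ref{T4} with a localized centrifugal wave packet, in the spirit of Bayly \cite{Ba}. As in Grenier's method \cite{Gr}, we compare it with the true solution by an energy estimate. The background is chosen so that the energy bound equals the growth rate of the packet.

\begin{proof}[Proof of Theorem \ref{T4}]
Axisymmetric solutions in $\mathcal D$ are global and regular, by the two-dimensional theory \cite{La}. Put $\epsilon=\nu^\beta$ and $\varsigma=\nu^{1-\beta/2}$. In this proof we use the scaling
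\[
s=\epsilon^{1/2}t,\qquad \um=\epsilon^{1/2}V,\qquad r\us=\epsilon G .
\]
Then \eqref{zero} becomes
\begin{align*}
\partial_sV+V\cdot\nabla V-\varsigma\Delta V+\nabla P&=r^{-3}(2G+\epsilon G^2+2Ar^2G)e_r,\\
(\partial_s+V\cdot\nabla-\varsigma\Delta_*)G&=2T\varsigma^2rV_r .
\end{align*}
The maximum principle for $G-T\varsigma^2r^2$ keeps $G$ bounded for bounded data.

\emph{Step 1: the background.} Fix $r_0\in(1,R)$ with $r_0^3<2$. Put $a=2/r_0^3$ and $\rho=r_0^3/r^3\in(0,2)$. Choose $g\in C_c^\infty(1,R)$ with
\[
ag'=(\rho-2)\chi_1+\chi_2 .
\]
Here $0\le\chi_1,\chi_2\le1$ are cutoffs with disjoint supports, $\chi_1(r_0)=1$, and the right side has integral zero. Then
\begin{equation}\label{rate}
|\rho-ag'|\le2,\qquad \rho(r_0)=-ag'(r_0)=1 .
\end{equation}
The pair $(0,G^0)$ with $G^0=e^{\varsigma s\Delta_*}g$ is an exact solution. It satisfies $\|G^0-g\|_{C^1}\lesssim\varsigma s$, because $g$ lies in the domain of every power of $\Delta_*$. For any other solution with bounded data, $b=a(G-G^0)$ obeys
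\begin{equation}\label{Vb}
\begin{aligned}
\partial_sV+V\cdot\nabla V-\varsigma\Delta V+\nabla P&=(\rho+e_1)\,b\,e_r,\\
(\partial_s+V\cdot\nabla-\varsigma\Delta_*)b&=(-ag'+e_2)V_r ,
\end{aligned}
\end{equation}
where $|e_1|\lesssim\epsilon$ and $|e_2|\lesssim\varsigma(1+s)$. Constants may now depend on $M$, $N$ and $j$.

\emph{Step 2: the packet.} We may assume that $\eta<\min(\beta,(1-\beta/2)/2)$. Put $h=\nu^{\eta/4}$ and $\delta=\nu^{N+j+1}$. Choose $k\in(2\pi/L)\mathbb Z$ with $k\approx h^{-2}$. Let $\phi(r)=\phi_0((r-r_0)/h)$, with a fixed nonzero $\phi_0\in C_c^\infty(\mathbb R)$. Define
\[
b^a=\delta e^s\phi\cos kz,\qquad V^a=b^ae_r-\delta e^s\frac{(r\phi)'}{rk}\sin kz\;e_z .
\]
The field $V^a$ is divergence free, and $n(s):=\|b^a\|\approx\delta e^sh^{1/2}$. Let $(V,b)$ solve \eqref{Vb} with data $(V^a,b^a)|_{s=0}$. Then $\|u(0)\|_{H^j}\lesssim\nu^\beta$ and $\|u^\circ(0)\|_{H^j}\lesssim\delta h^{-2j}\ll\nu^N$.

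Define $s_*\lesssim|\log\nu|$ by $\delta e^{s_*}=h^3$. On $[0,s_*]$ we have
\[
|e_1|+|e_2|+\varsigma k^2+\|\nabla(V^a,b^a)\|_{L^\infty}\lesssim h,\qquad \|V_z^a\|\lesssim h\,n .
\]
On the support of $\phi$, \eqref{rate} gives $|\rho-1|+|ag'+1|\lesssim h$. Hence $(V^a,b^a)$ solves \eqref{Vb}, with zero pressure, up to an error of norm $O(h\,n(s))$.

\emph{Step 3: comparison.} Let $D=(V-V^a,b-b^a)$. In the energy estimate for $D$, transport by $V$ drops out and the viscous terms are dissipative. By \eqref{rate}, the main coupling terms contribute
\[
\big|\langle(\rho-ag')(V_r-V_r^a),\,b-b^a\rangle\big|\le\|D\|^2 .
\]
Thus
\[
\tfrac d{ds}\|D\|\le(1+Ch)\|D\|+Ch\,n(s),\qquad D(0)=0 .
\]
It follows that $\|D(s_*)\|\le Chs_*e^{Chs_*}n(s_*)\le\frac12n(s_*)$ for small $\nu$. So $\|V_r(s_*)\|\gtrsim h^{7/2}$. The radial velocity has zero average in $z$, by incompressibility. At $t_*=\epsilon^{-1/2}s_*$ we therefore have
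\[
\|u^\circ(t_*)\|\ge\|u_r(t_*)\|\gtrsim\nu^{\beta/2+7\eta/8},
\]
which exceeds $\nu^{\beta/2+\eta}$ for small $\nu$.
\end{proof}

\appendix
\section{Basic Estimates}

The first lemma provides the weights used in the moment conditions.

\begin{lemma}\label{weights}
For $j=1,2$ there is a real solution $h_j$ of $(rh')'=r\kappa^2h$ such that $H_j=rh_j'$ equals $1$ at $r_j$ and $0$ at the other wall $r_i$. The function $H_j$ is monotone, and
\[
|H_j'|\lesssim K,\qquad 0\le H_j\lesssim|r-r_i|,\qquad \|H_j\|+K\|h_j\|\lesssim K^{-1/2}.
\]
\end{lemma}

\begin{proof}
Take a nonzero solution with $h'(r_i)=0$. Since $\kappa^2>0$, it keeps its sign, and $|h|$ increases away from $r_i$. So $H'=r\kappa^2h$ has one sign, and we can normalize $H(r_j)=1$.

We have $|H'|\approx K^2|h|$. The mean of $|h|$ between $r_i$ and $r$ is at most its mean over $(1,R)$, and the latter is $O(K^{-2})$. Hence $H\lesssim|r-r_i|$.

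Multiplying the equation by $h$ gives $\|h'\|^2+\|\kappa h\|^2=|h(r_j)|$. Therefore
\[
\|h\|_{L^\infty}^2\lesssim K^{-1}\big(\|h'\|^2+K^2\|h\|^2\big)\lesssim K^{-1}\|h\|_{L^\infty}.
\]
So $\|h\|_{L^\infty}\lesssim K^{-1}$, and the remaining bounds follow.
\end{proof}

The next statement is quoted from Romanov \cite{Ro} and from the estimates of the Airy function in \cite{CLWZ}, where $\mathcal A$ is denoted by $A_0$.

\begin{lemma}\label{airy}
Let $\mathcal A(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\mathrm{Ai}(t)\,dt$. There are $\delta_0,c,C>0$ such that, for $\Im\zeta\le\delta_0$, we have $\mathcal A(\zeta)\ne0$ and
\[
\Big|\frac{\mathcal A'(\zeta)}{\mathcal A(\zeta)}\Big|\le C(1+|\zeta|)^{1/2},\qquad \Re\frac{\mathcal A'(\zeta)}{\mathcal A(\zeta)}\le-c(1+|\zeta|)^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{profile}
For $\Im\zeta\le\delta_0$ and $Y\ge0$, put $\langle\zeta\rangle=1+|\zeta|$. Then
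\[
\Big|\frac{\mathcal A(\zeta+Y)}{\mathcal A(\zeta)}\Big|\le e^{-c\langle\zeta\rangle^{1/2}Y},\qquad
\Big|\frac{\mathcal A'(\zeta+Y)}{\mathcal A(\zeta)}\Big|\le C\langle\zeta\rangle^{1/2}e^{-c\langle\zeta\rangle^{1/2}Y}.
\]
\end{lemma}

\begin{proof}
The inequality $|\zeta+t|\ge|\zeta|/8$ holds on at least half of the interval $0\le t\le Y$. Indeed, if $|\zeta|\ge Y$ it holds for $t\le Y/2$. Otherwise it fails on a set of length at most $Y/4$. Integrating the second bound of Lemma \ref{airy} therefore gives the first estimate. The second estimate follows from the first bound of Lemma \ref{airy} and $\langle\zeta+Y\rangle\le\langle\zeta\rangle(1+Y)$, after decreasing $c$.
\end{proof}

\end{document}
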